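# The compressible Euler limit for global solutions of the Boltzmann–Fermi–Dirac equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the full compressible Euler system from global solutions of the Boltzmann–Fermi–Dirac equation, for as long as the Euler flow is $C^1$. The data need only converge in relative entropy, and nothing is assumed about large velocities. The result holds on the torus and in every bounded $C^2$ domain. It covers hard spheres with specular reflection, and integrable kernels with Maxwell reflection and any vanishing accommodation coefficient. The quantum parameter may vanish like any power of the Knudsen number, and the limit is then the classical Maxwellian. We also obtain the acoustic limit in optimal scaling, and a conditional Euler limit for the classical Boltzmann equation.

## 1. Introduction

### 1.1 Previous results

The known derivations of the compressible Euler system from Boltzmann-type equations are perturbative.

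- For the classical equation without boundary, see Nishida [Ni], Caflisch [Ca] and Guo–Jang–Jiang [GJJ].
- With walls, Hilbert expansions are justified for specular reflection in a half-space [GHW] and in a two-dimensional disk [HOW]. Jiang–Luo–Tang [JLT] treat Maxwell reflection in a half-space, with accommodation coefficient of order $\sqrt\varepsilon$ and a wall Maxwellian equal to the trace of the Euler Maxwellian.
- For fermions, Jiang–Zhou [JZ] prove the limit for hard spheres in $\mathbb R^3$. Their data agree with a Hilbert expansion up to $O(\varepsilon^3)$, and they require $\max T<2\min T$.

For global weak solutions the limit is a long-standing problem. The obstruction to the relative entropy method is the heat flux, a third velocity moment that entropy and energy do not control [SR]. For particle systems, Olla–Varadhan–Yau [OVY] avoid it by modifying the kinetic energy. Berthelin–Vasseur [BV] treat isentropic models. Alves [Alv] treats the nonisothermal BGK model, assuming uniform bounds on the sixth moment, the bulk velocity, the temperature and its inverse.

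Even the linearized (acoustic) limit of weak solutions is known only for amplitudes up to about $\sqrt\varepsilon$ [GL, JLM]. For fermions, global solutions were constructed in [Do, Li, Al]. Sampaio [Sa] recently proved their acoustic limit for amplitudes $\lambda$ with $\lambda\sqrt{\log(1/\lambda)}=o(\sqrt\varepsilon)$.

### 1.2 Setting

Let $\Omega$ be $\mathbb T^3$ or a bounded $C^2$ domain in $\mathbb R^3$ with outer normal $n$. Put $\mathcal D=\partial_t+v\cdot\nabla_x$ and $\langle v\rangle^2=1+|v|^2$. For $0<\varepsilon\le1$ and $\delta\ge0$ consider

$$\mathcal DF=\varepsilon^{-1}Q(F),\qquad Q=Q^+-Q^-=\iint B\,(X-Y)\,dv_*\,d\sigma,\qquad F(0)=F^{in},\tag{1}$$

$$X=F'F'_*(1-\delta F)(1-\delta F_*),\qquad Y=FF_*(1-\delta F')(1-\delta F'_*).$$

Here $0\le F\le1/\delta$, $z=v-v_*$, and $v',v'_*=\frac{v+v_*}2\pm\frac{|z|}2\sigma$ with $\sigma\in S^2$. The kernel $B$ is a function of $|z|$ and $\cos\vartheta=\sigma\cdot z/|z|$, and is positive almost everywhere. Hard spheres have $B=|z|$. The parameter $\delta$ is proportional to $\hbar^3$, and $\delta=0$ is the classical Boltzmann equation.

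**The wall.** At a boundary point let $d\nu=(v\cdot n)_+dv$ and $j[F]=\int F\,d\nu$. For a tangent vector $w$, $\theta>0$ and $j>0$, set

$$W_{w,\theta,j}=\big(\delta+e^{(|v-w|^2/2-\mu)/\theta}\big)^{-1},$$

with $\mu$ determined by $\int W\,d\nu=j$. Put $W=0$ if $j=0$. Maxwell's reflection law for fermions, with accommodation coefficient $\alpha\in[0,1]$, is

$$F(v-2(v\cdot n)n)=\mathcal RF(v):=(1-\alpha)F(v)+\alpha W_{u_w,T_w,j[F]}(v),\qquad v\cdot n>0.\tag{2}$$

The wall velocity $u_w(t,x)$ is tangent and $C^1$. The wall temperature $T_w(t,x)$ is positive and continuous. For $\delta=0$, (2) is the usual Maxwell law. On the torus we put $\alpha=0$.

A *solution* satisfies (1) along almost every characteristic segment, and its endpoint values satisfy (2). Its mass and energy are locally bounded in time, and $j[F]\in L^1_{loc}([0,\infty)\times\partial\Omega)$ if $\alpha>0$. For $\alpha=0$, a *weak solution* satisfies (1), including the initial condition, against test functions in $C^1_c([0,\infty)\times\bar\Omega\times\mathbb R^3)$ that are reflection invariant on the boundary.

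**The Euler flow.** Write a dot for $\partial_t+u\cdot\nabla$. Let $(\rho,u,p)\in C^1([0,\tau]\times\bar\Omega)$, with $\rho,p>0$, solve

$$\dot\rho=-\rho\operatorname{div}u,\qquad \rho\dot u=-\nabla p,\qquad \dot p=-\tfrac53p\operatorname{div}u,\qquad u\cdot n|_{\partial\Omega}=0.\tag{3}$$

See [Ma, Sc] for local existence. Fix $\delta_0>0$ with $p>\frac15(3\delta_0/4\pi)^{2/3}\rho^{5/3}$ everywhere. This says that the gas is above absolute zero. For $0\le\delta\le\delta_0$ there are then unique $a\in\mathbb R$ and $T>0$ [Lu] such that

$$M=\frac{e^\Phi}{1+\delta e^\Phi},\qquad \Phi=a-\frac{|\xi|^2}2,\qquad \xi=\frac{v-u}{\sqrt T},$$

satisfies $\int M\,dv=\rho$ and $\frac13\int|v-u|^2M\,dv=p$.

**Entropy.** Let $s(y)=y\log y+\delta^{-1}(1-\delta y)\log(1-\delta y)$, with $s(y)=y\log y-y$ if $\delta=0$. Then $s'(M)=\Phi$. Define

$$h(y|y_0)=s(y)-s(y_0)-s'(y_0)(y-y_0),\qquad H(F|M)=\iint h(F|M)\,dx\,dv.$$

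### 1.3 Results

Let $\Delta=\sup_{[0,\tau]\times\partial\Omega}(|u-u_w|+|T-T_w|)$ and

$$\eta=H(F^{in}|M(0))+\omega(\varepsilon)+\alpha\Delta^2.$$

The function $\omega$ is defined in (15). It depends only on $B$ and the range of $T$, and $\omega(\varepsilon)\to0$ as $\varepsilon\to0$. We have $\omega(\varepsilon)\le C\varepsilon$ for hard spheres, and more generally if

$$B\ge\beta(\cos\vartheta)\min(1,|z|^N)\quad\text{for some }N>0\text{ and some }\beta>0\text{ a.e.}\tag{4}$$

Unless stated otherwise, constants depend only on $\Omega,\tau,B,\delta_0$, the Euler flow, and bounds for $|u_w|,T_w,1/T_w$. They do not depend on $\varepsilon,\delta,\alpha$ or $F^{in}$.

**Theorem 1 (Euler limit).** *Let $0<\delta\le\delta_0$, and let $0\le F^{in}\le1/\delta$ have finite mass and energy.*

*(a) If $B\in L^1(dz\,d\sigma)$, then (1)–(2) has a unique global solution $F$.*

*(b) If $B\le C\langle z\rangle$ and $\alpha=0$, then every weak-$*$ limit point $F$, as $L\to\infty$, of the solutions with kernels $B1_{|z|\le L}$ is a global weak solution.*

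*In both cases, if $\eta\le1$, then with $\Lambda=e+1/\delta$,*

$$\operatorname*{ess\,sup}_{0\le t\le\tau}H(F(t)|M(t))\le C\eta\exp\Big(C\sqrt{\log(\Lambda/\eta)}\Big).\tag{5}$$

By (11) below, $\iint\langle v\rangle^2|F-M|\le C(\sqrt H+H)$. So (5) also controls the density, momentum and energy in $L^1$. The theorem has the following consequences.

1. For fixed $\delta$, the Euler limit holds whenever the data converge in relative entropy and $\alpha\Delta^2\to0$. In case (a) this allows an arbitrary wall with $\alpha\to0$ at any rate. It also allows every $\alpha\in[0,1]$ if the wall matches the Euler flow.
2. The right side of (5) is $\eta^{1-o(1)}$ as long as $\eta\to0$ and $\log\Lambda=o(\log^2\eta)$. For example, take hard spheres, $H(F^{in}|M(0))=O(\varepsilon)$ and $\delta=\varepsilon^k$ with any $k>0$. Then $H\le\varepsilon^{1-o(1)}$, and $F$ converges to the classical Maxwellian of $(\rho,u,p)$.

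To my knowledge this is the first unconditional derivation of the full compressible Euler system from global, non-perturbative solutions of a Boltzmann equation with unbounded velocities.

**Theorem 2 (classical equation, conditional).** *Let $\delta=0$, $B\le C\langle z\rangle$ and $1<q<\infty$. Let $F$ solve (1)–(2) on $[0,\tau]$, with $\langle v\rangle^7F$ bounded, not necessarily uniformly in $\varepsilon$. If $\eta\le1$, then (5) holds with $\Lambda=e+\|F\|_{L^q((0,\tau)\times\Omega\times\mathbb R^3)}$ and with $C$ depending also on $q$.*

Thus, for such solutions with $\eta=O(\varepsilon)$, the Euler limit can fail only if each $L^q$ norm reaches $\exp(c_q\log^2\varepsilon)$ along a subsequence.

For the last result let $\Omega=\mathbb T^3$ and fix $\delta>0$. Let $M_0$ be a constant equilibrium with $u=0$, $T=1$, and put $m_0=M_0(1-\delta M_0)$. Let $\mathcal I=\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}$. The *acoustic system* for $\phi(t,x,\cdot)\in\mathcal I$ is

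$$\int(\mathcal D\phi)\,\psi\,m_0\,dv=0\quad\text{for all }\psi\in\mathcal I.$$

It generates a unitary group on $L^2(\mathbb T^3;\mathcal I)$ with weight $m_0$.

**Theorem 3 (acoustic limit, optimal scaling).** *Assume (4) and $B\le C\langle z\rangle$. Let $\varepsilon\to0$ and $\lambda\to0$, with no relation between them. Let $F$ be weak solutions from Theorem 1(b) with $H(F^{in}|M_0)\le C_0\lambda^2$, and put $f=(F-M_0)/\lambda$. Suppose the $\mathcal I$-moments of $f^{in}$ converge in distributions to those of $m_0\bar g^{in}$, where $\bar g^{in}\in L^2(\mathbb T^3;\mathcal I)$. Then $f\rightharpoonup m_0\bar g$ weakly in $L^1(\langle v\rangle^2dt\,dx\,dv)$ on bounded time intervals, where $\bar g$ is the acoustic solution with data $\bar g^{in}$.*

**What is not proved.** The unconditional limit for DiPerna–Lions solutions at $\delta=0$ remains open. For non-integrable kernels we treat the weak solutions obtained by truncation, and only with $\alpha=0$.

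### 1.4 Method

The remainder estimate of [JLT, §3] rests on two mechanisms. First, the cubic term created by the Euler Maxwellian is split at a velocity threshold. Its tail is paid for by a weighted sup norm that may blow up like a power of $\varepsilon$, a device going back to [GJJ]. Second, the boundary term is dissipative when the wall matches the Euler state.

Lemma 5 resembles the first mechanism, and Lemma 6 makes the second nonlinear. No boundary layer then has to be constructed.

Our main step is to multiply the relative entropy by the Euler temperature. This weight comes from continuum thermodynamics [Da, FN]. At the kinetic level it replaces the flux $v|v|^2F$ by $vF\log F$. An *unweighted* sup bound then suffices, it enters only through $\sqrt{\log\|F\|_\infty}$, and the Pauli principle supplies it.

## 2. The temperature-weighted relative entropy

Put $m=M(1-\delta M)$ and $\kappa=5p/(2\rho T)$. Since $\nabla_\xi M=-\xi m$, integration by parts gives

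$$\int|\xi|^2m\,dv=3\rho,\qquad \int|\xi|^4m\,dv=15p/T.$$

Hence

$$\psi_1=\xi\otimes\xi-\tfrac13|\xi|^2I,\qquad \psi_2=\xi\big(\tfrac12|\xi|^2-\kappa\big)$$

are orthogonal to $\mathcal I$ in $L^2(m\,dv)$.

The quantities $\rho/T^{3/2}$ and $p/T^{5/2}$ depend only on $(a,\delta)$, with $\partial_a\rho=\int m\,dv$ and $\partial_ap=\rho T$. The strict Cauchy–Schwarz inequality $(\int|\xi|^2m)^2<\int m\int|\xi|^4m$ gives $\partial_a(p/\rho^{5/3})<0$. By the implicit function theorem, $(a,T)$ is a smooth function of $(\rho,p,\delta)$ down to $\delta=0$. So $a,T,1/T$ are bounded in $C^1$, uniformly in $\delta\in[0,\delta_0]$. In particular $M\asymp m\asymp\gamma(\xi)$, where $\gamma$ is the standard Gaussian density.

System (3) becomes

$$\dot a=0,\qquad \dot T=-\tfrac23T\operatorname{div}u,\qquad \dot u=-T\nabla a-\kappa\nabla T.$$

Substituting these in $\mathcal D\Phi$ gives

$$\mathcal D\Phi=\psi_1:\nabla u+T^{-1/2}\psi_2\cdot\nabla T.\tag{6}$$

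For a function $G(t,x,v)$, write $h=h(G|M)$. Then $\mathcal Dh=(s'(G)-\Phi)\mathcal DG-(G-M)\mathcal D\Phi$, and therefore

$$\mathcal D(Th)=T(s'(G)-\Phi)\,\mathcal DG+\mathsf r(G),\tag{7}$$

$$\mathsf r(G)=-\tfrac23T(\operatorname{div}u)\,h-T\,\nabla u:\psi_1\,(G-M)+\sqrt T\,\nabla T\cdot J.$$

The vector $J$ has two expressions:

$$J=\xi h-\psi_2(G-M)=\xi\big[s(G)-s(M)+(\kappa-a)(G-M)\big].\tag{8}$$

The second follows from $h=s(G)-s(M)-(a-|\xi|^2/2)(G-M)$, and it contains no cubic term. We use the first for small velocities and the second for large ones.

We need some elementary bounds. Since $s''(y)\ge1/y$, we have $h(y|y_0)\ge y\log(y/y_0)-y+y_0$. Young's inequality and the definition of $s$ then give, for $b\ge0$,

$$by\le h(y|y_0)+e^by_0,\qquad |s(y)|\le y+y|\log y|,\qquad y\log_-y\le by+e^{-b}.\tag{9}$$

Taking $b=\langle\xi\rangle^2/8$ gives

$$\langle\xi\rangle^2G\le8h+Ce^{|\xi|^2/8}\gamma.\tag{10}$$

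If $G\le\Lambda$, then (8) and (9) with $b=|v|$ give $h+|\mathsf r(G)|\le C_\Lambda(\langle v\rangle^2G+e^{-|v|/2})$. So these quantities are integrable as soon as $G$ has finite mass and energy.

Finally put

$$\ell=s'(G)-\Phi\in[-\infty,\infty],\qquad g=\max(-1,\min(\ell,1)).$$

Then

$$\gamma g^2\le Ch,\qquad \langle\xi\rangle^2|G-M-mg|\le8h+Cg^2e^{|\xi|^2/8}\gamma.\tag{11}$$

Indeed, $\partial_\ell G=G(1-\delta G)\asymp\gamma$ for $|\ell|\le1$, and $\partial_\ell h=\ell\,\partial_\ell G$. This gives the first bound. The second follows from Taylor's formula if $|\ell|\le1$, from $G\le M$ if $\ell<-1$, and from (10) if $\ell>1$.

## 3. The interior estimate

Fix $(t,x)$ and a bounded function $0\le G(v)\le1/\delta$ with finite mass and energy. Put

$$\mathsf h=\int h(G|M)\,dv,\qquad D=\frac14\iiint B\,(X-Y)\log\frac XY\,dv\,dv_*\,d\sigma.$$

The expression $(X-Y)\log(X/Y)$ is $0$ if $X=Y=0$, and $+\infty$ if exactly one of $X,Y$ vanishes.

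Let $\mathbb P$ and $\mathbb E$ refer to independent $\xi,\xi_*\sim\gamma$ and uniform $\sigma$. Norms are taken in $L^p(\gamma)$. Write $[g]=g'+g'_*-g-g_*$, and $g=\Pi g+g^\perp$, where $\Pi$ is the orthogonal projection onto $\mathcal I$.

We use the Wang Chang–Uhlenbeck diagonalization for Maxwell molecules [Ce, Ch. IV]. The operator $Pg(\xi)=\mathbb E(g(\xi')\mid\xi)$ is diagonal in the orthogonal basis of Burnett polynomials. Its eigenvalues are

$$2\int_0^1y^{2i+l+1}P_l(y)\,dy,\qquad i,l\ge0,$$

where $P_l$ is the Legendre polynomial. They tend to zero, so $P$ is compact. On $\mathcal I^\perp$ they are at most $2/5$. Since $\mathbb E[g]^2=4\|g^\perp\|_2^2-8\langle g^\perp,Pg^\perp\rangle$, we get $\|g^\perp\|_2^2\le\frac54\mathbb E[g]^2$.

We may discard a small set of collisions. Let

$$Z=\{|\xi-\xi_*|\ge r_0,\ \beta(\cos\vartheta)\ge r_0\},$$

where $\beta$ is the angular function in the lower bound on $B$, and $\beta=1$ if no such bound is assumed. Choose $r_0>0$ so that $\mathbb P(Z^c\mid\xi)\le1/40$ for all $\xi$. The set $Z$ is invariant under the collision symmetries, and $[g]=[g^\perp]$. Hence $\mathbb E(1_{Z^c}[g]^2)\le\frac{16}{40}\|g^\perp\|_2^2$, and

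$$\|g^\perp\|_2^2\le\tfrac52\,\mathbb E(1_Z[g]^2).\tag{12}$$

Define

$$d=\min\Big(1,\frac{(X-Y)\log(X/Y)}{\gamma\gamma_*}\Big),\qquad \mathsf d=\mathbb E(1_Z\,d).$$

**Lemma 4.** *For the function $g$ in (11), $\ \|g^\perp\|_2+\|g\|_4^2\le C(\sqrt{\mathsf d}+\mathsf h)$.*

*Proof.* Since $|g|\le1$, we may assume that $\mathsf h$ is smaller than a fixed constant. From $|g|\le|\Pi g|+\min(1,|g^\perp|)$ and (11),

$$\|g\|_4^4\le C\|g\|_2^4+8\|g^\perp\|_2^2\le C\mathsf h^2+8\|g^\perp\|_2^2.\tag{13}$$

Let $E=\{|\ell|>1/8\}$. Then $\gamma(E)\le C\mathsf h$ and $\gamma(E)\le8^4\|g\|_4^4$.

Consider a collision with at most one of its four velocities in $E$. We claim that $[g]^2\le Cd$. By symmetry, assume $\xi_*,\xi',\xi'_*\notin E$.

We have $G\ge c\gamma$ where $\ell\ge-1$, and $1-\delta G\ge c$ where $\ell\le1$. So $Y\ge c\gamma\gamma_*$ if $\ell(\xi)\ge0$, and $X\ge c\gamma'\gamma'_*=c\gamma\gamma_*$ otherwise. Also $\log(X/Y)=[\ell]$, and

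$$(X-Y)\log(X/Y)\ge c\max(X,Y)\min(1,[\ell]^2).$$

If $|\ell(\xi)|\le1$, then $[\ell]=[g]$. Otherwise $|[\ell]|\ge5/8$. Since $|[g]|\le4$, the claim follows.

It remains to count collisions with two velocities in $E$. Of the six pairs of velocities, two are independent pairs and four have the law of $(\xi,\xi')$. So (12) gives

$$\|g^\perp\|_2^2\le C\mathsf d+C\big(\gamma(E)^2+\langle1_E,P1_E\rangle\big).$$

As $\gamma(E)\to0$, the unit vectors $1_E/\sqrt{\gamma(E)}$ tend weakly to zero. Because $P$ is compact, the last bracket is $o(1)\gamma(E)$, uniformly in $E$. By (13) it is at most $o(1)(\mathsf h^2+\|g^\perp\|_2^2)$. For small $\mathsf h$ we absorb the last term, and then use (13) again. ∎

Let $K=\|\nabla u\|_\infty+\|\nabla T\|_\infty$ and $\mathsf t_R=\int G\log_+^2(e^{-R^2}G)\,dv$.

**Lemma 5.** *For every $R\ge1$,*

$$\Big|\int\mathsf r(G)\,dv\Big|\le CK\big(\sqrt{\mathsf d}+R\,\mathsf h+e^{-R^2/4}+\mathsf t_R\big).$$

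*Proof.* The first term of $\mathsf r$ contributes at most $CK\mathsf h$. We must estimate the integrals of $\psi_1(G-M)$ and of $J$.

*The region $|\xi|\le R$.* Use the first expression in (8). The term $\xi h$ contributes at most $R\mathsf h$. For $\psi=\psi_1$ or $\psi_2$, orthogonality to $\mathcal I$ gives

$$\int_{|\xi|\le R}\psi(G-M)=\int_{\mathbb R^3}\psi m g^\perp-\int_{|\xi|>R}\psi mg+\int_{|\xi|\le R}\psi(G-M-mg).$$

The first two terms are bounded by $C\|g^\perp\|_2+Ce^{-R^2/4}$. By (11), the third is bounded by

$$CR\,\mathsf h+C\int g^2\langle\xi\rangle e^{|\xi|^2/8}\gamma\,d\xi\le CR\,\mathsf h+C\|g\|_4^2.$$

Now apply Lemma 4.

*The region $|\xi|>R$.* Use the second expression in (8). Here

$$G\log_-G\le R|\xi|G+e^{-R|\xi|},\qquad G\log_+G\le R|\xi|G+G\log_+(e^{-R^2}G).$$

Using (9) and $|\xi|y\le|\xi|^2+y^2$, we obtain

$$|\xi|\,|s(G)|\le3R|\xi|^2G+|\xi|e^{-R|\xi|}+G\log^2_+(e^{-R^2}G).$$

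The other terms containing $G$ are at most $C|\xi|^2G$. By (10),

$$R\int_{|\xi|>R}|\xi|^2G\,dv\le CR\,\mathsf h+Ce^{-R^2/4}.$$

The terms containing only $M$, and the term $|\xi|e^{-R|\xi|}$, integrate to $O(e^{-R^2/4})$. ∎

To compare $\mathsf d$ with $D$, put $\varpi(\zeta)=\sup_T\mathbb P(Z\cap\{B<\zeta\})$. Here $z=\sqrt T(\xi-\xi_*)$, and $T$ ranges over a compact interval containing all the Euler temperatures. Then

$$\mathsf d\le CD/\zeta+\varpi(\zeta).\tag{14}$$

Define

$$\omega(\varepsilon)=\inf_{0<\zeta\le1}\big(\varepsilon/\zeta+\sqrt{\varpi(\zeta)}\big).\tag{15}$$

The laws of $z$ are dominated by a multiple of one Gaussian, and $B>0$ a.e. Hence $\varpi(\zeta)\to0$ as $\zeta\to0$, and so $\omega(\varepsilon)\to0$. Under (4), $\varpi(\zeta_0)=0$ for some $\zeta_0>0$, so $\omega\le C\varepsilon$. If only $B\ge\beta\min(|z|^N,|z|^{-N})$, which allows integrable kernels, then $\varpi(\zeta)\le C\exp(-c\zeta^{-2/N})$ and $\omega\le C\varepsilon\log^{N/2}(2/\varepsilon)$.

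## 4. The wall estimate

Fix a boundary point. Let $W=W_{w,\theta,j}$ with $j>0$. Put $\mathsf e=|v-w|^2/2$ and $\mathsf e_F=(\mu+\theta\log\delta)_+$, with $\mathsf e_F=0$ if $\delta=0$. We claim that, for $r>0$ and with an absolute constant $C$,

$$\int_{v\cdot n<r}W\,d\nu\le\frac{r^2}{2\theta}\,j,\qquad \int(\mathsf e-\mathsf e_F)^2\,W(1-\delta W)\,d\nu\le C\theta^2j.\tag{16}$$

For the first bound, let $\varphi(y)$ be the integral of $W$ over the plane $v\cdot n=y$. Then $\varphi(0)e^{-y^2/2\theta}\le\varphi(y)\le\varphi(0)$. So $j\ge\theta\varphi(0)$, while the left side is at most $\varphi(0)r^2/2$.

For the second, note that the image of $\nu$ under $\mathsf e$ is $2\pi\mathsf e\,d\mathsf e$. If $\mathsf e_F\le\theta$, then $W\asymp e^{(\mu-\mathsf e)/\theta}$ and the bound follows by direct integration. If $\mathsf e_F>\theta$, then $W(1-\delta W)\le\delta^{-1}e^{-|\mathsf e-\mathsf e_F|/\theta}$, so the integral is at most $C\theta^3\mathsf e_F/\delta$. In this case $j\ge\pi\mathsf e_F^2/(2\delta)$, because $W\ge1/(2\delta)$ for $\mathsf e\le\mathsf e_F$. This proves (16).

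Let $\mathcal E(\theta)=\int\mathsf eW\,d\nu$ at fixed $j$. It does not depend on $w$. For every $0\le G\le1/\delta$ with $j[G]=j$,

$$\int(v\cdot n)W\,d\nu\ge\tfrac12\sqrt\theta\,j,\qquad 0\le\mathcal E'(\theta)\le Cj,\qquad \int\mathsf eW\,d\nu\le\int\mathsf eG\,d\nu+C\theta j.\tag{17}$$

The first bound follows from (16) with $r=\sqrt\theta$. For the second, differentiating at fixed $j$ gives

$$\mathcal E'(\theta)=\theta^{-2}\min_{y\in\mathbb R}\int(\mathsf e-y)^2W(1-\delta W)\,d\nu.$$

For the third, $\delta W\le\frac12$ where $\mathsf e>\mathsf e_F$, and $\delta W\ge\frac12$ where $\mathsf e<\mathsf e_F$. Hence

$$(\mathsf e-\mathsf e_F)(W-G)\le2|\mathsf e-\mathsf e_F|\,W(1-\delta W).$$

Integrate, and use $j[W]=j[G]$, Cauchy–Schwarz and (16).

The next lemma is a nonlinear form of the boundary dissipation in [JLT]. For a matched classical wall it is the Darrozès–Guiraud inequality. For a related use of the accommodation coefficient in an incompressible limit, see [BGP].

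**Lemma 6.** *If $0\le G\le1/\delta$ is bounded and $\int\langle v\rangle^2G\,d\nu<\infty$, then*

$$\int h(\mathcal RG|M)\,d\nu\le\int h(G|M)\,d\nu+C\alpha\Delta^2\int(v\cdot n)\,G\,d\nu.$$

*Proof.* We may assume $j=j[G]>0$. Let $W=W_{u_w,T_w,j}$, and let $W^0=W_{u,T,j}$ be what a matched wall would emit. Put

$$I=\int h(G|W^0)\,d\nu,\qquad I_w=\int h(W|W^0)\,d\nu.$$

The function $s'(W^0)-s'(M)$ is constant in $v$, and $G,W,W^0$ have the same flux. By convexity,

$$\int\big(h(\mathcal RG|M)-h(G|M)\big)d\nu\le\alpha\int\big(h(W|M)-h(G|M)\big)d\nu=\alpha(I_w-I).$$

Next, $I_w\le\int(W-W^0)(s'(W)-s'(W^0))\,d\nu$. Since $u$ and $u_w$ are tangent, this integral equals

$$\Big(\frac1T-\frac1{T_w}\Big)\big(\mathcal E(T_w)-\mathcal E(T)\big)+\frac j2\Big(\frac1T+\frac1{T_w}\Big)|u-u_w|^2.$$

By (17), $I_w\le C_1\Delta^2j$.

To bound $j$, split at $v\cdot n=r$ and use (9) and (16) on the grazing part:

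$$j\le\frac1r\int(v\cdot n)G\,d\nu+\frac Ib+\frac{e^br^2}{2bT}\,j.$$

Choose $b=1+2C_1\Delta^2$, and then $r$ so that the last coefficient is $1/2$. This gives $I_w\le I+C\Delta^2\int(v\cdot n)G\,d\nu$. ∎

## 5. Global solutions and their entropy inequality

Put

$$\mathcal H(t)=\iint T\,h(F|M)\,dx\,dv,\qquad \mathcal P_F(t)=\int_0^t\!\int_{\partial\Omega}\int_{\mathbb R^3}(v\cdot n)^2F.$$

**Proposition 7.** *Let $\delta>0$, let $B\ge0$ be integrable, and let $F^{in}$ be as in Theorem 1. Then (1)–(2) has a unique global solution. For $t\le\tau$ it satisfies*

$$\mathcal H(t)+\frac1\varepsilon\int_0^t\!\!\int TD\le\mathcal H(0)+\int_0^t\!\!\iint\mathsf r(F)+C\alpha\Delta^2\mathcal P_F(t),\tag{18}$$

$$\mathcal P_F(t)\le C\iint|v|\,(F(t)+F^{in})+C\int_0^t\!\!\iint|v|^2F,\tag{19}$$

*with $C$ independent of $B$. The solutions in Theorem 2 satisfy the same inequalities.*

The fixed point argument is Dolbeault's [Do]. We give the details because of the wall. "Green's formula" means integration along characteristic segments [CIP, Ch. 9]. In Steps 1 and 2 only, constants may depend on all parameters and on the length of the time interval.

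*Proof.* Let $k=\|B\|_{L^1}/\delta$. Then $Q^-(F)\le kF$ and $Q^+(F)\le k(1/\delta-F)$. So $S(F)=F+Q(F)/k$ takes values in $[0,1/\delta]$.

Write $\mathcal M_G=\iint\langle v\rangle^2G$. The pre–post collisional change of variables shows that $S$ is Lipschitz in $L^1$ and that $\mathcal M_{S(F)}\le3\mathcal M_F$. Equation (1) reads

$$\mathcal DF=\tfrac k\varepsilon(S-F),\tag{20}$$

with $S=S(F)$.

*Step 1: a given source.* Let $0\le S\le1/\delta$ with $\mathcal M_S$ bounded. Put $F^0=0$. Let $F^{i+1}$ solve (20) with initial value $F^{in}$ and incoming values $\mathcal RF^i$. The map $\mathcal R$ preserves order and the interval $[0,1/\delta]$. So the $F^i$ and their traces increase to a limit $F\le1/\delta$. By (17) and induction, each $F^i$ has finite mass and energy, and finite mass and energy fluxes.

Extend $n$ and $u_w$ to $C^1$ fields in $\bar\Omega$, and let $\mathsf e=|v-u_w|^2/2$. Put

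$$A_i=\mathcal M_{F^{in}}+\int_0^t(\mathcal M_{F^{i+1}}+\mathcal M_S),\qquad J_i=\alpha\int_0^t\!\int_{\partial\Omega}j[F^i].$$

Apply Green's formula to $F^{i+1}$ with the weights $1$, $\mathsf e$ and $v\cdot n(x)$. Using $F^i\le F^{i+1}$ and (17), we get

$$\iint F^{i+1}(t)\le CA_i,\qquad \iint\mathsf eF^{i+1}(t)\le C(A_i+J_i),$$

$$J_i\le C\mathcal P_{F^{i+1}}(t)\le CA_i+C\iint|v|F^{i+1}(t).$$

Absorb the last term using $C|v|\le\mathsf e/2+C'$, and apply Gronwall's lemma:

$$\mathcal M_{F^{i+1}}(t)+J_i\le C\Big(\mathcal M_{F^{in}}+\int_0^t\mathcal M_S\Big).\tag{21}$$

By monotone convergence, $F$ solves (20) and (2), and satisfies the same bound.

*Step 2: the fixed point.* Since $W$ increases with $j$, we have $\int|W_{u_w,T_w,j}-W_{u_w,T_w,\tilde j}|\,d\nu=|j-\tilde j|$. So $\mathcal R$ is nonexpansive in $L^1(d\nu)$. For two solutions of (20) and (2) with the same data and sources $S,\tilde S$, Green's formula gives

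$$\|(F-\tilde F)(t)\|_{L^1}\le\frac k\varepsilon\int_0^t\|S-\tilde S\|_{L^1}.$$

When $\alpha=0$, obtain this by integrating first over $|v|\le L$, where the boundary terms cancel.

Consider the map sending $G$ to the solution with source $S(G)$. By (21), for large $A$ it preserves the closed set $\{0\le G\le1/\delta,\ \mathcal M_G(t)\le Ae^{At}\}$. It is a contraction for the norm $\sup_te^{-A't}\|G(t)\|_{L^1}$ when $A'$ is large. This proves existence and uniqueness on every bounded time interval.

*Step 3: proof of (19).* Apply Green's formula with the weight $v\cdot n(x)1_{|v|\le L}$. The boundary integrand is nonnegative. Let $L\to\infty$ and use $\int vQ\,dv=0$.

*Step 4: the collision term.* With the convention $0\cdot\infty=0$, we claim that for a.e. $(t,x)$,

$$\int(s'(F)-\Phi)\,Q(F)\,dv\le-D.\tag{22}$$

First, $\int\Phi Q\,dv=0$, because $\langle v\rangle^2Q^\pm$ is integrable. Next,

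$$s'(F)_+Q^+\le Q^+\log_+(1/\delta)+kF,\qquad s'(F)_-Q^-\le kF\log_-F.$$

Both are integrable, and the other two parts of $s'(F)Q$ are nonpositive. So either the left side of (22) is $-\infty$, or $|s'(F)|Q^\pm$ is integrable. In the latter case the usual symmetrization is legitimate and gives equality.

*Step 5: proof of (18).* Run Step 1 with the fixed source $S=S(F)$. By uniqueness, $F^i\uparrow F$. By convexity,

$$s'(F^i)(S-F^i)\le s(S)-s(F^i)\le C_\delta\langle v\rangle(S+F)+2e^{-|v|},\tag{23}$$

and the right side is integrable. This justifies (7) for $F^i$ along characteristics: truncate $s'$ at $\pm L$, and use monotone convergence on the positive and negative parts.

Let $b_i=\int_0^t\int_{\partial\Omega}\int Th(F^i|M)\,d\nu\in[0,\infty)$, and let $\mathcal H_i$ be the weighted relative entropy of $F^i$. Since $u\cdot n=0$, $M$ is reflection invariant on the wall. Green's formula, (7) and Lemma 6 give

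$$\mathcal H_{i+1}(t)\le\mathcal H(0)+b_i-b_{i+1}+C\alpha\Delta^2\mathcal P_F(t)+\int_0^t\!\!\iint\Big(\mathsf r(F^{i+1})+\tfrac k\varepsilon T\big(s'(F^{i+1})-\Phi\big)(S-F^{i+1})\Big).$$

Because $b_i\ge0$, we have $\liminf(b_i-b_{i+1})\le0$. Pass to the limit along a subsequence that realizes this lower limit. For the term containing $s'$, use Fatou's lemma with the majorant (23). For the other terms, use dominated convergence. Since $k(S-F)=Q(F)$, (22) yields (18).

Finally, in the setting of Theorem 2, the bound on $\langle v\rangle^7F$ makes $\langle v\rangle^2Q^\pm$, $Q^+\log_+F$, $Q^-\log_-F$ and the boundary energy fluxes integrable. So Steps 3 and 4 apply, and (7) can be integrated directly for $F$. Lemma 6 then gives (18). ∎

## 6. Proofs of Theorems 1 and 2

### The estimate

Insert Lemma 5 in (18). By (14) and Young's inequality,

$$CK\sqrt{\mathsf d}\le\frac{TD}{2\varepsilon}+C\Big(\frac{K^2\varepsilon}\zeta+K\sqrt{\varpi(\zeta)}\Big).$$

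Hence, for all $R\ge1$ and $0<\zeta\le1$,

$$\mathcal H(t)\le\mathcal H(0)+CKR\int_0^t\mathcal H+C\alpha\Delta^2\mathcal P_F(t)+CK\Big(\frac{K\varepsilon}\zeta+\sqrt{\varpi(\zeta)}+e^{-R^2/4}+\int_0^\tau\!\!\int\mathsf t_R\Big).\tag{24}$$

In (19), use (10), and use (9) with $b$ a large fixed multiple of $|v|$. Since $\alpha\Delta^2$ is bounded, this gives

$$C\alpha\Delta^2\mathcal P_F(t)\le\tfrac12\mathcal H(t)+\tfrac12\mathcal H(0)+C\int_0^t\mathcal H+C\alpha\Delta^2.$$

Optimize in $\zeta$ and apply Gronwall's lemma. As $\mathcal H\asymp H(F|M)$,

$$\sup_{t\le\tau}H(F|M)\le Ce^{CR}\Big(\eta+e^{-R^2/4}+\int_0^\tau\!\!\int\mathsf t_R\Big).\tag{25}$$

For Theorem 1(a), take $R^2=4\log(\Lambda/\eta)$. Then $F\le1/\delta\le e^{R^2}$, so $\mathsf t_R=0$, and (5) follows.

For Theorem 2, the bound $\log_+^2y\le C_qy^{q-1}$ gives $\int_0^\tau\int\mathsf t_R\le C_qe^{-(q-1)R^2}\Lambda^q$. Take $R^2=\frac{4q}{q-1}\log(\Lambda/\eta)$. Again (5) follows.

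### Theorem 1(b)

Let $F_L$ be the solution with kernel $B_L=B1_{|z|\le L}$, and let $Q_L$ be the corresponding collision operator. Mass and energy are conserved because $\alpha=0$. Suppose $F_L\rightharpoonup^*F$ along a sequence.

Estimate (24) holds for $F_L$ with the same constants, and with $\varpi$ replaced by $\varpi_L\le\varpi+Ce^{-cL^2}$. So (25) holds with $\eta+o(1)$ in place of $\eta$. By convexity and weak lower semicontinuity, $F$ satisfies (5).

It remains to show that $F$ is a weak solution. Weak stability of this kind is due to Lions [Li]. Here is a short proof for our setting, with $\varepsilon,\delta$ fixed.

*Large relative velocities.* For $V\ge0$ and $0\le G\le1/\delta$,

$$\iint_{|z|>V}\langle z\rangle\,(GG_*+G'G'_*)\,dv_*\,d\sigma\le\frac C\delta\int_{|w-v|>V/2}\langle w-v\rangle\,G(w)\,dw.\tag{26}$$

The loss term is immediate. For the gain term, the symmetry $\sigma\mapsto-\sigma$ reduces us to $\cos\vartheta\ge0$, and we bound $G'$ by $1/\delta$. At fixed $(v,\sigma)$, the map $v_*\mapsto v'_*$ is injective with Jacobian $(1+\cos\vartheta)/8\ge1/8$, as in [ADVW]. Also $|v'_*-v|\ge|z|/\sqrt2$. This proves (26).

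By the energy bound, collisions with $|z|>V$ therefore contribute $O(1/V)$ to the weak formulation, uniformly in $L$. The same holds for $F$.

*Velocity averaging.* For $0\le G\le1/\delta$, interpolation gives $\int\langle w\rangle G\le C_\delta(1+\int\langle w\rangle^2G)^{4/5}$. So (26) with $V=0$ bounds $Q_L(F_L)$ in $L^{5/4}_{loc}$. The averaging lemma [GLPS] says that if $F_L$ and $\mathcal DF_L$ are bounded in $L^p_{loc}$ for some $p>1$, then their averages against compactly supported smooth functions of $v$ are locally strongly compact. After extraction, $F_L(t,x,\cdot)\rightharpoonup^*F(t,x,\cdot)$ for a.e. $(t,x)$.

*Bounded relative velocities.* By dominated convergence, it now suffices to show that $G\mapsto\int\varphi\,Q_V(G)\,dv$ is sequentially weak-$*$ continuous on $\{0\le G\le1/\delta\}$, for $\varphi\in C_c(\mathbb R^3)$.

The quartic terms in $X-Y$ cancel. Take $\xi=v$. Each remaining term is the expectation of a fixed bounded weight times two or three values of $G$. Any three velocities determine the collision, so the weight can be approximated in $L^1(\mathbb P)$ by sums of products of bounded functions of those three velocities.

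By symmetry, we are left with $\mathbb E\big(f_1(\xi)f_2(\xi')f_3(\xi'_*)\big)$, where $f_1,f_2,f_3$ converge weak-$*$. This equals $\langle Uf_1,f_2\otimes f_3\rangle_{L^2(\gamma\otimes\gamma)}$, where $Uf=\mathbb E(f(\xi)\mid\xi',\xi'_*)$. Given the collision sphere, $\xi$ and $\xi'$ are independent and uniform on it. Hence $U^*U=P$, and $U$ is compact. So $Uf_1$ converges strongly, while $f_2\otimes f_3$ converges weakly. This completes the proof. ∎

## 7. Proof of Theorem 3

Fix $\tau$. Apply (18) to the constant Euler state, for which $\mathsf r=0$. The truncated solutions satisfy

$$\sup_tH(F_L|M_0)\le C_0\lambda^2,\qquad \int_0^\tau\!\!\int D\le C_0\varepsilon\lambda^2.\tag{27}$$

The first bound passes to $F$. By (11), $\langle v\rangle^2|f|$ is bounded by a term that is $O(\lambda)$ in $L^1$, plus $C\lambda^{-1}|g|e^{|v|^2/8}\gamma$, with $g/\lambda$ bounded in $L^\infty_tL^2(\gamma\,dx\,dv)$. So $f$ is relatively weakly compact in the stated space, and we only need to identify its limit in distributions.

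By a diagonal argument we may replace $F$ by $F_L$, with $L$ so large that $(F-F_L)/\lambda\to0$ in distributions and $\varpi_L(\zeta_0)=o(\lambda^2)$.

*The form of the limit.* Define $g,\mathsf h,\mathsf d$ relative to $M_0$. By (11) and Lemma 4,

$$\int\langle v\rangle^2|F-M_0-m_0\Pi g|\,dv\le C(\sqrt{\mathsf d}+\mathsf h).$$

By (14) and (27), the right side is $o(\lambda)$ in $L^1_{t,x}$. So every limit point of $f$ has the form $m_0\bar g$, with $\bar g\in L^\infty(0,\tau;L^2(\mathbb T^3;\mathcal I))$.

*The dynamics.* Let $\phi$ be a smooth acoustic solution and let $A\in\mathbb R$. By (6), the acoustic system is the linearization of (3) in the variable $\Phi$. By the theory of symmetric hyperbolic systems [Ma], for small $\lambda$ there is a smooth Euler flow on $[0,\tau]$ with

$$\Phi=\Phi_0+A\lambda\phi+O(\lambda^2\langle v\rangle^2),\qquad T=1+O(\lambda),\qquad K=O(\lambda),$$

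where $\Phi_0=s'(M_0)$. Let $M$ be its equilibrium. We have the identity

$$h(F|M)=h(F|M_0)-(\Phi-\Phi_0)(F-M_0)+h(M_0|M).$$

Since $\iint\langle v\rangle^2|F-M_0|=O(\lambda)$, it gives, uniformly in $t$,

$$\frac{\mathcal H(t)}{\lambda^2}=\frac{H(F(t)|M_0)}{\lambda^2}-A\iint f\phi\,(t)+\frac{A^2}2\iint m_0\phi^2+O(\lambda).$$

The integral $\iint m_0\phi^2$ is constant in time, and $\mathcal H=O(\lambda^2)$.

Apply (24) with $\zeta=\zeta_0$ and $R^2=8\log(1/\lambda)$. For small $\lambda$ we have $\mathsf t_R=0$, so

$$\mathcal H(t)\le\mathcal H(0)+O(\lambda^3R+\lambda^2\varepsilon)+o(\lambda^2)=\mathcal H(0)+o(\lambda^2).$$

Therefore

$$A\Big(\iint f^{in}\phi(0)-\iint f\phi\,(t)\Big)\le C_0+o(1).$$

Since $A$ is an arbitrary real number, the bracket tends to zero, uniformly in $t$. Thus, for a.e. $t$,

$$\iint m_0\,\bar g(t)\,\phi(t)=\iint m_0\,\bar g^{in}\phi(0).$$

Let $\phi(0)$ run through a countable dense set of smooth data. Because the acoustic group is unitary, $\bar g$ is the acoustic solution with data $\bar g^{in}$. The limit point is unique, so the whole family converges. ∎
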